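\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\bfrak}{\mathfrak{b}}
\newcommand{\ep}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hgt}{\operatorname{ht}}

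\begin{document}

\title[Hecke fields of bounded degree]{On a conjecture of Serre for Hecke fields of bounded degree: congruences and determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre conjectured a power-saving bound for the number of Hecke eigenforms of fixed weight and level $N$ whose eigenvalues generate a field of given degree. We deduce this conjecture, with the essentially optimal bound $O(N^\ep)$, from Vojta's height inequality, a proof of which was announced in December 2026. The result holds at every level, and extends to regular algebraic cusp forms on $\GL_n$ over totally real and CM fields. The main step does not use Vojta's inequality. It is an $\ell$-adic determinant method that bounds the number of such forms with a given residual Galois representation; at prime level this bound is a power of $\log N$.
\end{abstract}

\maketitle

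\section{Introduction}

The Fourier coefficients of a newform $f$ generate a number field $K_f$, the Hecke field of $f$. In weight two, $[K_f:\Q]$ is the dimension of the abelian variety attached to $f$, so these degrees describe how modular Jacobians decompose up to isogeny. Computation suggests that the degree is nearly always large. This paper concerns the exceptions.

Fix an even weight $k\ge2$, and let $s(N,k)$ be the dimension of the space of cusp forms of weight $k$ on $\Gamma_0(N)$. Take a basis of eigenforms for the operators $T_p$ with $p\nmid N$, and let $s(N,k)_d$ count the members whose eigenvalues generate a field of degree $d$. Trivially,
\[ s(N,k)_d\le s(N,k)=N^{1+o(1)}. \]
Serre \cite{Ser97} proved that $s(N,k)_d=o(s(N,k))$ as $N\to\infty$ through integers prime to a fixed prime, and raised the problem of saving a power \cite[p.~89]{Ser97}. Following Sarnak and Zubrilina \cite{SZ}, we state it as a conjecture.

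\begin{conjecture}[Serre]\label{conj_Serre}
For fixed $k$ and $d$ there is an $\alpha<1$ such that $s(N,k)_d\ll s(N,k)^\alpha$.
\end{conjecture}

For $k=2$ and $d=1$ one is counting elliptic curves, and the conjecture is known \cite{BS96}. For general $d$, the strongest estimate we know of in the literature is that of \cite{SZ}. In weight two and prime level it saves a factor $\exp(c(\log N)^\beta)$, for any $\beta<2/(d+2)$. (See \S\ref{sec_known} for other work.) We prove the following.

\begin{thm}\label{thm_main}
Admit Vojta's inequality (Theorem \ref{thm_Vojta} below). Fix $k\ge2$, $d\ge1$ and $\ep>0$. The number of newforms $f$ of weight $k$ and any nebentypus, such that $[K_f:\Q]\le d$ and every prime dividing the level of $f$ divides $N$, is $\ll_{k,d,\ep}N^\ep$. In particular,
\[ s(N,k)_d\ll_{k,d,\ep}N^\ep, \]
so Conjecture \ref{conj_Serre} holds with every $\alpha>0$. The $\Q$-simple factors of $J_1(N)$ of dimension at most $d$ have total dimension $\ll_{d,\ep}N^\ep$.
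\end{thm}

A proof of Vojta's inequality has been announced, together with a Lean formalization \cite{OAI26}. It has not yet been refereed (see \cite[\S1.6]{Bar26}), and we have not verified it. A reader who does not accept it should read Theorem \ref{thm_main} as conditional. The inequality enters only through Theorem \ref{thm_DMC}, and we have no power saving at all levels without it.

The argument has three parts, which we now describe.

\subsection{Forms in a single congruence class (\S\ref{sec_det} and \S\ref{sec_class})}
The method applies equally to $\GL_n$. Fix a totally real or CM field $F$, integers $n,d\ge1$, and an irreducible algebraic representation $\xi$ of $\mathrm{Res}_{F/\Q}\GL_n$ over $\C$. Let $\Fcal(N)$ be the set of cuspidal automorphic representations $\pi$ of $\GL_n(\A_F)$ such that
\begin{itemize}
\item $\pi_\infty$ has the infinitesimal character of the dual of an $\Aut(\C)$-conjugate of $\xi$;
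\item $\pi$ is unramified at every finite place not dividing $N$;
\item the field of rationality $\Q(\pi)$ has degree at most $d$.
\end{itemize}
Fix also a prime $\ell$ and an isomorphism $\overline{\Q}_\ell\simeq\C$. Each $\pi\in\Fcal(N)$ has an $\ell$-adic Galois representation $\rho_\pi$, with semisimplified reduction $\bar\rho_\pi$.

Given a continuous semisimple $\bar\rho:G_F\to\GL_n(\overline{\F}_\ell)$, let $L$ be the fixed field of its kernel, and put
\[ h(\bar\rho,N)=1+\dim_{\F_\ell}\Hom(G_{L,N},\Z/\ell\Z). \]
Our main technical result says that a congruence class is at most slightly more than exponentially large in this rank.

\begin{thm}\label{thm_class}
There is a constant $C=C(F,\xi,d,\ell)$ with the following property. Let $N$ be divisible by $\ell D_F$, let $\bar\rho$ be as above, and write $h=h(\bar\rho,N)$. Then
\[ \#\{\pi\in\Fcal(N):\bar\rho_\pi\simeq\bar\rho\}\le\Big(2+\frac{\log N}{h}\Big)^{Ch}. \]
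\end{thm}

This is unconditional, and so is its first consequence.

\begin{cor}\label{cor_class}
Fix $\bar\rho$. For large $N$, the number of $\pi\in\Fcal(N)$ with $\bar\rho_\pi\simeq\bar\rho$ is at most
\[ \exp\Big(C'\,\frac{\log N\,\log\log\log N}{\log\log N}\Big), \]
and it is at most $(\log N)^{C'}$ if $N$ is prime. Here $C'$ may also depend on $\bar\rho$.
\end{cor}

\subsection{Discriminant multiplicities (\S\ref{sec_DMC})}
It remains to count the classes and to bound $h$. Both tasks come down to counting number fields. The relevant statement was proposed by Duke \cite{Duk98} and by Ellenberg and Venkatesh \cite{EV05}.

\begin{conjecture}[Discriminant multiplicity]\label{conj_DMC}
For each $\nu\ge2$ and $\ep>0$, the number of fields $K$ of degree $\nu$ with $D_K=D$ is $\ll_{\nu,\ep}D^\ep$.
\end{conjecture}

\begin{thm}\label{thm_reduction}
There is a $\nu_0=\nu_0(F,n,d)$ such that, if Conjecture \ref{conj_DMC} holds in all degrees $\nu\le\nu_0$, then $|\Fcal(N)|\ll_{F,\xi,d,\ep}N^\ep$ for every $\ep>0$.
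\end{thm}

For elliptic curves over $\Q$, an implication of this kind is known: see \cite{BS96} and \cite[\S6]{PTW21}. That argument passes through integral points on Mordell curves. It has no counterpart in higher weight, where the forms are not parametrized by a variety.

\subsection{Vojta's inequality (\S\ref{sec_Vojta})}
We need only the following case of Vojta's Main Conjecture \cite{Voj87}. It follows from the truncated form \cite[Conj.~2.3]{Voj98} that is the subject of \cite{OAI26}. We write $m_\infty(B,\cdot)$ for the archimedean local height of a divisor $B$.

\begin{letterthm}[{announced in \cite[Thm.~A]{OAI26}}]\label{thm_Vojta}
Let $Y$ be a smooth projective variety over $\Q$, let $B$ be a reduced simple normal crossings divisor, let $A$ be an ample divisor, and let $\ep>0$. For all $y\in Y(\Q)$ outside a proper Zariski closed subset,
\[ h_{K_Y}(y)+m_\infty(B,y)\le\ep h_A(y)+O(1). \]
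\end{letterthm}

\begin{thm}\label{thm_DMC}
Theorem \ref{thm_Vojta} implies Conjecture \ref{conj_DMC}.
\end{thm}

This step is auxiliary and we claim no priority for it; we include a proof for lack of a reference. Combining it with Theorem \ref{thm_reduction} gives the general form of our result.

\begin{cor}\label{cor_GLn}
Admit Theorem \ref{thm_Vojta}. Then $|\Fcal(N)|\ll_{F,\xi,d,\ep}N^\ep$ for every $\ep>0$.
\end{cor}

Shin and Templier \cite{ST14} proved that $\Fcal(N)$ is finite. Corollary \ref{cor_GLn} is a quantitative version of their theorem for regular algebraic weights.

\subsection{Concluding sections}
In \S\ref{sec_known} we review earlier work on Conjecture \ref{conj_Serre}. The appendices in \S\ref{sec_app} prove two routine consequences of the bound on $[\Q(\pi):\Q]$.

\subsection{Notational conventions}
We write $D_K$ for the absolute value of the discriminant of $K$, and $G_{K,N}$ for the Galois group of the maximal extension of $K$ unramified outside $N\infty$. A finite place $v$ has norm $q_v$, and $\omega(N)$ is the number of primes dividing $N$. We regard $\overline{\Q}$ as a subfield of $\C$, and use the fixed isomorphism $\overline{\Q}_\ell\simeq\C$ without comment. In \S\ref{sec_class} and \S\ref{sec_DMC}, constants may depend on $F,\xi,d,\ell$, and $C$ may change from line to line.

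\section{The determinant method}\label{sec_det}

The determinant method of Bombieri and Pila \cite{BP89}, in the $p$-adic form due to Heath-Brown \cite{HB02}, evaluates $M$ integer-valued functions at $M$ congruent points. If the points depend on few parameters, the resulting determinant is divisible by a high power of the modulus. If it is also nonzero and not too large, then $M$ must be small.

Our points will be Galois representations. The parameters are the matrix entries of the images of a set of generators. We need no information about the relations among those generators.

Let $\Ocal$ be the ring of integers of a finite extension of $\Q_\ell$, and let $G$ be a profinite group topologically generated by $g_1,\dots,g_m$. For $J\ge1$ put
\begin{equation}\label{eq_Lambda}
\Lambda(J)=|\Ocal/\ell\Ocal|^{n^2m}\binom{n^2m+J}{J}.
\end{equation}
A \emph{polynomial function} of a representation $\rho:G\to\GL_n(\Ocal)$ is a polynomial over $\Ocal$ in finitely many of the entries $\rho(g)_{ab}$, with $g\in G$.

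\begin{lemma}\label{lem_det}
Let $\rho_1,\dots,\rho_M:G\to\GL_n(\Ocal)$ be continuous homomorphisms, and let $b_1,\dots,b_M$ be polynomial functions. If $M\ge\Lambda(J)$, then $\det(b_j(\rho_i))$ is divisible by $\ell^{J(M-\Lambda(J))}$.
\end{lemma}

\begin{proof}
Partition the indices $i$ according to the value of $(\rho_i(g_1),\dots,\rho_i(g_m))$ modulo $\ell$. There are at most $|\Ocal/\ell\Ocal|^{n^2m}$ parts. On one part we can write $\rho_i(g_t)=A_t+\ell X_t(i)$, where $A_t$ does not depend on $i$ and $X_t(i)\in M_n(\Ocal)$.

Modulo $\ell^J$, all the $\rho_i$ factor through a common finite quotient of $G$. In that quotient, every element is a word in $g_1,\dots,g_m$ with positive exponents. Hence, on our part, each $b_j(\rho_i)$ is congruent modulo $\ell^J$ to a polynomial over $\Ocal$, independent of $i$, in the $n^2m$ entries of the matrices $\ell X_t(i)$. Monomials of degree at least $J$ may be discarded, and at most $\binom{n^2m+J}{J}$ monomials remain.

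Taking all parts together, we find that $(b_j(\rho_i))=U+\ell^JV$, where $U$ and $V$ have entries in $\Ocal$ and $U$ has rank at most $\Lambda(J)$. Expand the determinant multilinearly in the columns. Every nonzero term takes at least $M-\Lambda(J)$ columns from $\ell^JV$.
\end{proof}

In the application, the determinant will be nonzero and of size at most $(NM)^{CM}$. We may therefore take $J\asymp\log(NM)$, and conclude that $M<2\Lambda(J)$. The point is that $\Lambda(J)=e^{o(J)}$ as soon as $m=o(J)$.

\section{Forms in a single congruence class}\label{sec_class}

Throughout this section $\ell D_F\mid N$, and $S$ is the set of places of $F$ dividing $N$.

\subsection{Context: automorphic inputs}
For $\pi\in\Fcal(N)$ and a finite place $v\notin S$, let $\alpha_{v,1}(\pi),\dots,\alpha_{v,n}(\pi)$ be the Satake parameters. Put
\[ P_{\pi,v}(T)=\prod_{j=1}^n\big(T-q_v^{(n-1)/2}\alpha_{v,j}(\pi)\big)=\sum_{j=0}^n(-1)^jq_v^{j(j-1)/2}t_{v,j}(\pi)T^{n-j}, \]
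so that the $t_{v,j}(\pi)$ are the eigenvalues of the standard Hecke operators. We use the following facts.

\smallskip
\noindent\emph{(a) Rationality} \cite[Thm.~3.13]{Clo90}. The group $\Aut(\C)$ acts on $\Fcal(N)$, with $P_{\sigma\pi,v}=\sigma P_{\pi,v}$. The orbit of $\pi$ has $[\Q(\pi):\Q]\le d$ elements.

\smallskip
\noindent\emph{(b) Integrality.} There is an integer $s_0\ge0$, depending only on $F$ and $\xi$, such that the numbers
\[ \gamma_{v,j}(\pi)=q_v^{s_0+(n-1)/2}\alpha_{v,j}(\pi) \]
are algebraic integers. Indeed, $\pi$ contributes to the Betti cohomology of a locally symmetric space with coefficients in a conjugate of $\xi$ \cite[\S3.5]{Clo90}. The $j$th Hecke operator at $v$, multiplied by $q_v^{s_0j}$, preserves the image of the integral cohomology. The factor is needed only to clear the denominators of $\mathrm{diag}(\varpi_v,\dots,\varpi_v,1,\dots,1)^{\pm1}$ on a lattice in the coefficients.

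\smallskip
\noindent\emph{(c) Galois representations} \cite[Thm.~A]{HLTT16}, \cite{Sch15}. There is a continuous semisimple $\rho_\pi:G_{F,N}\to\GL_n(\overline{\Q}_\ell)$ for which the geometric Frobenius at each $v\notin S$ has characteristic polynomial $P_{\pi,v}$. By Lemma \ref{lem_coeff}, we may take all the $\rho_\pi$ to have values in $\GL_n(\Ocal)$, for one ring $\Ocal$ depending only on $n,d,\ell$.

\smallskip
\noindent\emph{(d) Conductors.} By Lemma \ref{lem_cond}, the conductor of $\pi$ has norm at most $N^C$. There are only finitely many possibilities for $\pi_\infty$, so $\Fcal(N)$ is finite by Harish-Chandra's finiteness theorem.

\smallskip
\noindent\emph{(e) Rankin--Selberg $L$-functions.} Write $\pi=\pi^u\otimes|\det|^w$, with $\pi^u$ unitary and $w$ real. The restriction of the central character of $\pi$ to the diagonally embedded $\R_{>0}$ is $t\mapsto t^c$, where the integer $c$ is the same for all conjugates of $\xi$. Thus $w$ is constant on $\Fcal(N)$, and the central character of $\pi^u$ is trivial on $\R_{>0}$. In particular, if $\pi\ne\pi'$, then $\pi'^u$ is not a twist of $\pi^u$ by a power of $|\det|$.

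For $\pi\neq\pi'$, the completed $L$-function of $\pi^u\times\widetilde{\pi}'^u$ is therefore entire and satisfies the usual functional equation \cite{JPSS83,MW89}. It is bounded in vertical strips \cite{GS01}, and its conductor is at most $N^C$ by (d) and \cite{BH97}. Its local factors have no poles in $\mathrm{Re}\,s>1$. At a finite place, the reciprocal of the local factor is a polynomial in $q_v^{-s}$ of degree at most $n^2$ with constant term $1$. Finally, $|\alpha_{v,j}(\pi^u)|\le q_v^{1/2}$ for $v\notin S$ \cite{JS81}.

\subsection{Linear independence}
Let $\mu=(\mu_v)_{v\notin S}$ run over families of partitions with at most $n$ parts, almost all of them empty. Put $\|\mu\|=\prod_vq_v^{|\mu_v|}$. With $s_{\mu_v}$ denoting the Schur polynomial, define
\[ a_\pi(\mu)=\prod_vs_{\mu_v}\big(\alpha_{v,1}(\pi^u),\dots,\alpha_{v,n}(\pi^u)\big),\qquad
b_\pi(\mu)=\prod_vs_{\mu_v}\big(\gamma_{v,1}(\pi),\dots,\gamma_{v,n}(\pi)\big). \]
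Then $b_\pi(\mu)=\|\mu\|^\kappa a_\pi(\mu)$, with $\kappa=s_0+(n-1)/2-w$ independent of $\pi$.

By (a) and (b), $b_\pi(\mu)$ is an algebraic integer and $b_{\sigma\pi}(\mu)=\sigma b_\pi(\mu)$. By (c), it is a polynomial function of $\rho_\pi$. Since $s_{\mu_v}(1,\dots,1)\le n^{|\mu_v|}$, the last bound in (e) gives
\begin{equation}\label{eq_size}
|b_\pi(\mu)|\le\|\mu\|^C.
\end{equation}

The next lemma is an almost-orthogonality estimate of the kind used by Duke and Kowalski \cite{DK00}. Its exponent is immaterial.

\begin{lemma}\label{lem_indep}
Let $\Gcal\subset\Fcal(N)$ have $M\geq1$ elements. The matrix $(b_\pi(\mu))$, with $\pi\in\Gcal$ and $\|\mu\|\le(NM)^C$, has rank $M$.
\end{lemma}

\begin{proof}
It is enough to prove this with $a_\pi(\mu)$ in place of $b_\pi(\mu)$. Fix a smooth function $W\ge0$ supported in $[1/2,2]$ with $W(1)=1$. For a positive integer $z\equiv1\pmod N$, put $X=z^{n[F:\Q]}$, and consider the Gram matrix
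\[ \mathsf G(\pi,\pi')=\sum_\mu a_\pi(\mu)\overline{a_{\pi'}(\mu)}\,W(\|\mu\|/X). \]
The choice $\mu_v=(v(z),\dots,v(z))$ has $\|\mu\|=X$. It also has $|a_\pi(\mu)|=1$, because the central character of $\pi^u$ is unitary. Hence $\mathsf G(\pi,\pi)\ge1$.

Now let $\pi\ne\pi'$. By Cauchy's identity, for $\mathrm{Re}\,s\ge3$,
\[ \sum_\mu a_\pi(\mu)\overline{a_{\pi'}(\mu)}\|\mu\|^{-s}=L^S(s,\pi^u\times\widetilde\pi'^u). \]
We estimate this function on the line $s=-2+it$, using (e). The product of all the finite local factors is $O(1)$ on $\mathrm{Re}\,s=3$. By the functional equation and Stirling's formula, it is therefore $\ll N^C(1+|t|)^C$ on our line. Removing the factors in $S$ multiplies this by at most $\prod_{v\in S}(1+q_v^3)^{n^2}\le N^C$. The function is entire, and has polynomial growth in the strip by the Phragm\'en--Lindel\"of principle.

Mellin inversion, followed by a shift of the contour to $\mathrm{Re}\,s=-2$, now gives $\mathsf G(\pi,\pi')\ll N^CX^{-2}$. We can choose $z\le(NM)^C$ so that this is less than $1/M$ in absolute value. Then $\mathsf G$ is strictly diagonally dominant, and hence invertible.
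\end{proof}

\subsection{Proof of Theorem \ref{thm_class}}
Let $\Gcal$ be the set to be counted, and suppose that $M=|\Gcal|\ge1$. Then $\bar\rho$ is realized over the residue field of $\Ocal$, so $[L:F]\ll1$.

For $\pi\in\Gcal$, the reduction of $\rho_\pi|_{G_{L,N}}$ is unipotent, so $\rho_\pi(G_{L,N})$ is a pro-$\ell$ group. Hence all these $\rho_\pi$ factor through $G=\Gal(L'/F)$, where $L'$ is the maximal pro-$\ell$ extension of $L$ unramified outside $N\infty$. By the Burnside basis theorem, $G$ is topologically generated by
\[ m\le h+[L:F]\ll h \]
elements. Define $\Lambda(J)$ by \eqref{eq_Lambda} with this $m$.

Let $\Gcal^*$ be the union of the $\Aut(\C)$-orbits that meet $\Gcal$, so that $M^*=|\Gcal^*|\le dM$. By Lemma \ref{lem_indep}, there are $\mu_1,\dots,\mu_{M^*}$ with $\|\mu_j\|\le(NM)^C$ such that
\[ \Delta=\det\big(b_\pi(\mu_j)\big)_{\pi\in\Gcal^*,\,1\le j\le M^*}\ne0. \]
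This determinant is an algebraic integer, and $\Aut(\C)$ permutes its rows. Thus $\Delta^2$ is a nonzero rational integer. By \eqref{eq_size}, there is a constant $C_1$ such that
\[ |\Delta|\le(NM)^{C_1M}. \]

Put $J=\lfloor3C_1\log(NM)\rfloor+1$, and suppose that $M\ge2\Lambda(J)$. By Lemma \ref{lem_det}, every $M\times M$ minor taken from the rows in $\Gcal$ has $\ell$-adic valuation at least $JM/2$. The other rows are integral, so the Laplace expansion shows that $\ell^{JM}$ divides $\Delta^2$. This gives $J\log\ell\le2C_1\log(NM)$, which is false because $3\log2>2$. We conclude that
\[ M<2\Lambda(J). \]

For $0<\theta\le1$, the binomial theorem gives $\binom{a+b}{b}\le(1+1/\theta)^a(1+\theta)^b$. Therefore $M\le(2/\theta)^{Ch}(NM)^{C\theta}$. For $\theta$ below a fixed constant, the power of $M$ on the right is at most $M^{1/2}$ and can be absorbed. After rescaling $\theta$ by that constant and enlarging $C$, we obtain
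\begin{equation}\label{eq_theta}
M\le(2/\theta)^{Ch}N^{C\theta}\qquad\text{for all }0<\theta\le1.
\end{equation}
The choice $\theta=\min(1,h/\log N)$ proves the theorem.\qed

\subsection{Proof of Corollary \ref{cor_class}}
Replace $N$ by $\ell D_FN$. The field $L$ is now fixed, so class field theory gives $h\ll_{\bar\rho}\omega(N)$. The function $x\mapsto x\log(2+x^{-1}\log N)$ is increasing. Both bounds follow from Theorem \ref{thm_class}, the first because $\omega(N)\ll\log N/\log\log N$.\qed

\subsection{Further remarks}
\begin{remark}[Sharpness]
The quadratic twists of the cusp form of weight $12$ and level $1$ give at least $2^{\omega(N)}$ rational newforms unramified outside $N$. They all have the same residual representation at $\ell=2$, for which $h\asymp\omega(N)$. So exponential dependence on $h$ is unavoidable in Theorem \ref{thm_class}. Moreover, the bound $N^\ep$ for the first count in Theorem \ref{thm_main} cannot be replaced by $\exp(o(\log N/\log\log N))$.
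\end{remark}

\begin{remark}[Comparison with counting traces]
In the method of Faltings and Serre, an $\ell$-adic representation is identified by its traces at a finite set of Frobenius elements. Suppose optimistically that $O(h)$ primes of size $(\log N)^{O(1)}$ suffice. Counting the possible traces then gives only $(\log N)^{O(h)}$, which need not be $N^{o(1)}$ when $h=o(\log N)$. Theorem \ref{thm_class} replaces the base $\log N$ by $2+(\log N)/h$, and this is what the next section needs.
\end{remark}

\section{Relation to the discriminant multiplicity conjecture}\label{sec_DMC}

\subsection{Proof of Theorem \ref{thm_reduction}}
Take $\ell=2$. Enlarging $N$ by a bounded factor, we may assume that $\ell D_F\mid N$. Let $\mathbf k$ be the residue field of $\Ocal$, and put
\[ \nu_0=\ell\,[F:\Q]\,|\GL_n(\mathbf k)|. \]
If $K$ has degree at most $\nu_0$ and is unramified outside $N\infty$, then $D_K$ divides $N^C$. By the divisor bound and the hypothesis, there are $\ll_\eta N^\eta$ such fields, for every $\eta>0$. We use this twice.

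First, $\bar\rho_\pi$ is determined by its field $L$, which is one of these fields, together with a homomorphism $\Gal(L/F)\to\GL_n(\mathbf k)$. Hence only $\ll_\eta N^\eta$ residual representations occur.

Second, each nonzero element of $\Hom(G_{L,N},\Z/\ell\Z)$ cuts out one of these fields, and each field arises at most $\ell-1$ times. (This is the link between Conjecture \ref{conj_DMC} and torsion in class groups that is noted in \cite{EV05} and quantified in \cite[\S4]{PTW21}.) Thus $\ell^{h}\ll_\eta N^\eta$, and so
\[ h(\bar\rho_\pi,N)\le2\eta\log N+O_\eta(1) \]
uniformly in $\pi$. Summing \eqref{eq_theta} over the residual representations gives
\[ |\Fcal(N)|\ll_{\theta,\eta}N^{\eta+2C\eta\log(2/\theta)+C\theta}. \]
To make the exponent less than $\ep$, choose $\theta$ first and then $\eta$.\qed

\subsection{Deduction of Theorem \ref{thm_main}}
Let $f$ be a newform of weight $k\ge2$ and nebentypus $\chi$. It gives a cuspidal representation $\pi$ of $\GL_2(\A_\Q)$ with
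\[ P_{\pi,p}(T)=T^2-a_p(f)T+\chi(p)p^{k-1} \]
at the primes not dividing the level. This $\pi$ determines $f$, its weight $\xi$ depends only on $k$, and $\Q(\pi)=K_f$. The first assertion is therefore a case of Corollary \ref{cor_GLn}.

A newform of level $N'\mid N$ occurs at level $N$ with multiplicity equal to the number of divisors of $N/N'$, which is $\ll_\ep N^\ep$. This gives the bound for $s(N,k)_d$. Finally, the simple factors of $J_1(N)$ correspond to the Galois orbits of weight two newforms of level dividing $N$. They occur with the same multiplicities and have dimension $[K_f:\Q]$.\qed

\section{Relation to Vojta's inequality}\label{sec_Vojta}

\subsection{Context}
We prove Theorem \ref{thm_DMC} by applying Theorem \ref{thm_Vojta} to $k$-tuples of fields with the same discriminant. (In this section $k$ is a large auxiliary integer, not a weight.) The principal terms will be linear in $k$, while the losses will not depend on $k$.

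The use of $k$-tuples to bound a discriminant multiplicity is due to Ellenberg and Venkatesh \cite[Prop.~4.8]{EV05}; it is presented as a method of moments in \cite[\S5]{PTW21}. Applying Vojta's inequality on a blow-up to bound common divisors is an idea of Silverman \cite{Sil05}, and Yasuda \cite{Yas18} formulated the inequality for singular varieties in terms of discrepancies. The random congruence used below is the linear hash function of Carter and Wegman \cite{CW79}.

\subsection{An inequality for integral points}
Let $\Gamma$ be a group of even permutations of the coordinates $x_1,\dots,x_m$ of $\A^m$, and suppose that its elements have order at most $e$. We consider ideals of $\overline\Q[x_1,\dots,x_m]$ of the form
\begin{equation}\label{eq_ideal}
\bfrak=(y_1^{a_1},\dots,y_j^{a_j}).
\end{equation}
Here $1\le j\le m$, the $a_i$ are positive integers, and $y_1,\dots,y_m$ are polynomials with algebraic integer coefficients that generate the algebra $\overline\Q[x_1,\dots,x_m]$. Put $c(\bfrak)=\sum_{i\le j}1/a_i$.

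For each prime $p$, fix a valuation $v_p$ of $\overline\Q$ with $v_p(p)=1$. For $P\in\overline\Z{}^m$ write
\[ v_p(\bfrak,P)=\min_{i\le j}a_iv_p(y_i(P)),\qquad\hgt(P)=\sum_{i=1}^m\log^+|x_i(P)|. \]
We also write $t^+=\max(t,0)$.

\begin{lemma}\label{lem_Vojta}
Admit Theorem \ref{thm_Vojta}. Let $\mathcal B$ be a finite set of ideals \eqref{eq_ideal}, and let $\ep>0$. There is a nonzero polynomial $\Phi$ such that
\[ \sum_p\max_{\bfrak\in\mathcal B}\,(c(\bfrak)-e)^+\,v_p(\bfrak,P)\log p\le(1+\ep)\hgt(P)+O(1) \]
for all $P\in\overline\Z{}^m$ with $\Phi(P)\ne0$ whose $\Gamma$-orbit is stable under $\Gal(\overline\Q/\Q)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the variety.} Enlarge $\mathcal B$ so that it is stable under $\Gamma$ and $\Gal(\overline\Q/\Q)$. Let $H=\sum_i\{x_i=\infty\}$ on $(\mathbb P^1)^m$. Extend the product of the ideals in $\mathcal B$ to $(\mathbb P^1)^m$ by taking the closure of its zero scheme, and apply functorial principalization \cite[Ch.~3]{Kol07}.

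We obtain a smooth projective variety $X$ over $\Q$ and a $\Gamma$-equivariant birational morphism $X\to(\mathbb P^1)^m$. Let $X^\circ$ be the preimage of $\A^m$. On $X^\circ_{\overline\Q}$, each $\bfrak$ becomes the ideal of a divisor $\Theta_\bfrak$. These divisors and the exceptional locus lie in a single simple normal crossings divisor $\sum E_i$.

Let $\Theta$ be the coefficientwise maximum of the $\Q$-divisors $(c(\bfrak)-e)^+\Theta_\bfrak$, extended to $X$ by taking its closure. It is effective, $\Gamma$-invariant and defined over $\Q$. Both $\Theta$ and the pullback of $H$ descend to $\Q$-Cartier divisors on $X/\Gamma$.

Choose a resolution $Y\to X/\Gamma$, and let $\Theta_Y$ and $H_Y$ be the pullbacks to $Y$. We arrange that the support $B$ of $H_Y$ has simple normal crossings. Let $\Theta_Y^\circ$ be $\Theta_Y$ with its components in $B$ removed. The form $\Omega=dx_1\wedge\dots\wedge dx_m$ is $\Gamma$-invariant, so we may take $K_Y=\mathrm{div}_Y(\Omega)$.

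\emph{Step 2: a comparison of divisors.} We claim that
\begin{equation}\label{eq_divisors}
K_Y+B+H_Y\ge\Theta_Y^\circ.
\end{equation}
For a divisorial valuation $E'$ of $\overline\Q(x_1,\dots,x_m)$, put $a(E')=\ord_{E'}\Omega+1$. Let $E$ be a prime divisor of $Y_{\overline\Q}$, and let $E'$ lie above it, with ramification index $r$. The inertia group is a cyclic subgroup of $\Gamma$, so $r\le e$. We have
\[ a(E')=r(\ord_E\Omega+1),\qquad\ord_{E'}H=r\ord_EH_Y,\qquad\ord_{E'}\Theta=r\ord_E\Theta_Y. \]
We shall use repeatedly that a wedge product of logarithmic differentials has at most a simple pole along any divisor.

Suppose first that $E\subset B$. Then $a(E')\ge\sum_i\ord_{E'}x_i\ge-\ord_{E'}H$. Dividing by $r$ gives \eqref{eq_divisors} along $E$.

Suppose next that $E\not\subset B$, so that the center of $E'$ meets $X^\circ$. Then $a(E')>0$, and hence the integer $\ord_E\Omega$ is nonnegative. This suffices if $\ord_{E'}\Theta=0$, so assume that $\ord_{E'}\Theta>0$.

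In the notation \eqref{eq_ideal}, $\Omega$ is a constant multiple of $dy_1\wedge\dots\wedge dy_m$. So for every $i$ and every $\bfrak$,
\[ a(E_i)\ge\sum_{t=1}^m\ord_{E_i}y_t\ge c(\bfrak)\ord_{E_i}\Theta_\bfrak. \]
It follows that $a(E_i)\ge\ord_{E_i}\Theta+e$ whenever $E_i$ occurs in $\Theta$. Writing $\Omega$ in local coordinates adapted to $\sum E_i$, we find that
\[ a(E')\ge\sum_ia(E_i)\ord_{E'}(E_i)\ge\ord_{E'}\Theta+e\ge\ord_{E'}\Theta+r. \]
Dividing by $r$ gives $\ord_E\Omega\ge\ord_E\Theta_Y$. This proves \eqref{eq_divisors}.

\emph{Step 3: heights.} We use the standard functorial properties of local heights \cite[Ch.~2]{BG06}. Outside a fixed hypersurface, a point $P$ as in the statement determines a point $y\in Y(\Q)$. Since $P$ is integral and Galois conjugation permutes its coordinates, $h_{H_Y}(y)=\hgt(P)+O(1)$.

Integrality also shows that the finite places contribute $O(1)$ in total to the height of $y$ with respect to any fixed divisor supported in $B$. In particular, $h_B(y)=m_\infty(B,y)+O(1)$.

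The divisor $H_Y$ is big, so $h_A(y)\ll\hgt(P)+1$ outside a proper closed subset. After enlarging the excluded hypersurface, Theorem \ref{thm_Vojta} and \eqref{eq_divisors} give
\[ h_{\Theta_Y^\circ}(y)\le(1+\ep)\hgt(P)+O(1). \]
The archimedean part of the left side is bounded below. Its part at $p$ agrees with the local height of $P$ with respect to $\Theta$ at $v_p$. By the definition of $\Theta$, this is at least $(c(\bfrak)-e)^+v_p(\bfrak,P)\log p$ for every $\bfrak\in\mathcal B$. These last two statements hold up to errors that are bounded for each $p$ and vanish for almost all $p$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm_DMC}}
Fix the degree $\nu\ge2$ and a signature. Put $e=\nu!$, and fix an integer $k>e^2$. Let $\mathcal K$ be a set of $M$ pairwise nonisomorphic fields of this degree and signature, all with $D_K=D$, and suppose that $1\le M\le D$. We shall prove that
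\begin{equation}\label{eq_goal}
k\log M\le C_\nu\log D+O_{\nu,k}(1),
\end{equation}
where $C_\nu$ depends only on $\nu$. For $k>C_\nu$ and $D$ large, this rules out $M=D$, so \eqref{eq_goal} applies to the set of all such fields. Since $k$ is arbitrary, the theorem follows. We may assume that $D$ is large in terms of $\nu$ and $k$.

\smallskip
\emph{Step 1: the ideals.} Consider the affine space with coordinates
\[ \alpha_i,\beta_i\in\A^\nu,\quad t_i\in\A^1\quad(1\le i\le k),\qquad u\in\A^{2\nu},\quad u_0\in\A^1. \]
Let $\Gamma=S_\nu^k$, where the $i$th factor permutes the coordinates of $\alpha_i$ and of $\beta_i$ simultaneously. These permutations are even and have order at most $e$.

For $\alpha,\beta\in\A^\nu$, let $\varphi(\alpha,\beta)\in\A^{2\nu}$ have as its entries the sums
\[ \sum_j\alpha_j^a\quad(1\le a\le\nu),\qquad\sum_j\alpha_j^a\beta_j\quad(0\le a<\nu). \]
Our first ideal is
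\[ \bfrak_0=\big(t_i+u\cdot\varphi(\alpha_i,\beta_i)-u_0\ :\ 1\le i\le k\big). \]
Its generators can replace the $t_i$ as coordinates. So it has the form \eqref{eq_ideal}, with $c(\bfrak_0)=k$.

The other ideals detect ramification. Choose $\tau_1,\dots,\tau_k\in S_\nu$, not all trivial. For each cycle $(j_0\,j_1\cdots j_{f-1})$ of each $\tau_i$, choose a primitive $f$th root of unity $\zeta$. For $0\le b<f$, consider the linear forms
\begin{equation}\label{eq_forms}
\sum_{a=0}^{f-1}\zeta^{-ab}\alpha_{i,j_a},\qquad\sum_{a=0}^{f-1}\zeta^{-ab}\beta_{i,j_a}.
\end{equation}
Taken over all $i$, all cycles and all $b$, these form a basis for the linear forms in the $\alpha_i$ and $\beta_i$.

Raise each form with $b\ge1$ to the power $ef/b$, which is an integer, and let $\bfrak$ be the ideal that these powers generate. A cycle of length $f$ contributes $2\sum_{b<f}b/(ef)=(f-1)/e$ to $c(\bfrak)$. Hence
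\begin{equation}\label{eq_c}
c(\bfrak)=\frac1e\sum_{i=1}^k\big(\nu-\#\{\text{cycles of }\tau_i\}\big).
\end{equation}
Let $\mathcal B$ consist of $\bfrak_0$ and all these ideals. Let $\Phi$ be the polynomial given by Lemma \ref{lem_Vojta} with $\ep=1/k$. It depends only on $\nu$ and $k$.

\smallskip
\emph{Step 2: many integral points.} Order the embeddings of each $K\in\mathcal K$ so that $\Ocal_K$ is a lattice in one fixed real subspace $V\subset\C^\nu$, determined by the signature. This subspace is Zariski dense. The lattice has covolume $\asymp D^{1/2}$. Its nonzero vectors have length $\gg1$, so by Minkowski's second theorem its covering radius is $\ll D^{1/2}$.

View $\Phi$ as a polynomial in $(u,u_0)$. Let $\Phi_0$ be one of its nonzero coefficients, and let $\Phi_1$ be the homogeneous part of $\Phi_0$ of highest degree. Choose open balls $U_1,\dots,U_k\subset V\times V\times\R$ such that $|\Phi_1|$ is bounded away from zero on $U_1\times\dots\times U_k$, and such that the coordinates of $\alpha$ are distinct at every point $(\alpha,\beta,t)\in U_i$. For large $D$, the polynomial $\Phi_0$ has no zero on $DU_1\times\dots\times DU_k$.

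For each $K$, the ball $DU_i$ contains $\gg(D^{\nu-1/2})^2D=D^{2\nu}$ points $(\alpha,\beta,t)\in\Ocal_K\times\Ocal_K\times\Z$. Let $\mathcal A_i\subset\Z^{2\nu+1}$ be the set of the resulting vectors $(\varphi(\alpha,\beta),t)$, as $K$ runs over $\mathcal K$.

The first $\nu$ entries of such a vector determine the minimal polynomial of $\alpha$, which generates $K$. Given $\alpha$, the next $\nu$ entries determine $\beta$, because the trace form is nondegenerate. So each vector arises at most $\nu$ times, and
\[ |\mathcal A_i|\gg MD^{2\nu}. \]
All entries of these vectors are $O(D^\nu)$.

\smallskip
\emph{Step 3: a common congruence.} Choose a prime $Q\asymp MD^{2\nu}$ with $|\mathcal A_i|\ge2kQ$ for every $i$. Since $D$ is large, $Q>D$, and distinct elements of $\mathcal A_i$ remain distinct modulo $Q$.

Choose $(u,u_0)$ uniformly at random modulo $Q$. Let $Z_i$ be the number of $(\varphi,t)\in\mathcal A_i$ with
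\[ t+u\cdot\varphi\equiv u_0\pmod Q. \]
One element satisfies this with probability $1/Q$. Two distinct elements both satisfy it with probability $1/Q^2$ or $0$. Thus $Z_i$ has mean at least $2k$, and variance at most its mean. By Chebyshev's inequality, $Z_i=0$ with probability at most $1/(2k)$.

Hence some $(u,u_0)$ has $Z_i>0$ for every $i$. Select corresponding fields $K_i$ and points $(\alpha_i,\beta_i,t_i)\in DU_i$. Since $\Phi_0$ does not vanish at this tuple, $\Phi$ specializes to a nonzero polynomial in $(u,u_0)$ of bounded degree. We can therefore lift $u$ and $u_0$ to integers of size $O(Q)$ so that the resulting point $P$ has $\Phi(P)\ne0$.

The point $P$ is integral, its $\Gamma$-orbit is Galois stable, and
\begin{equation}\label{eq_height}
\hgt(P)\le k(2\nu+1)\log D+(2\nu+1)\log Q+O(1).
\end{equation}

\smallskip
\emph{Step 4: the local contributions.} By construction, $v_Q(\bfrak_0,P)\ge1$. So the prime $Q$ contributes at least $(k-e)\log Q$ to the sum in Lemma \ref{lem_Vojta}.

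Now let $p\mid D$ with $p>\nu$. Then $p$ is tamely ramified in the compositum of the Galois closures of the $K_i$. Let $\sigma$ generate the inertia group at $v_p$, and let $\tau_i$ be the permutation that it induces on the embeddings of $K_i$. By the formula for a tame discriminant, $\tau_i$ has $\nu-v_p(D)$ cycles.

Consider a cycle $(j_0\cdots j_{f-1})$ of $\tau_i$. The conjugate $\alpha_{i,j_0}$ lies in $\Q_p^{\mathrm{ur}}(\varpi)$, where $\varpi^f=p$. We have $\sigma\varpi=\zeta\varpi$ for a primitive $f$th root of unity $\zeta$. Write
\[ \alpha_{i,j_0}=\sum_{b=0}^{f-1}c_b\varpi^b, \]
with integral $c_b\in\Q_p^{\mathrm{ur}}$. Since $\alpha_{i,j_a}=\sigma^a\alpha_{i,j_0}$, the first form in \eqref{eq_forms} takes the value $fc_b\varpi^b$. This has valuation at least $b/f$, and the same holds for the second form.

The ideal $\bfrak\in\mathcal B$ given by these choices therefore has $v_p(\bfrak,P)\ge e$. By \eqref{eq_c}, it has $c(\bfrak)=kv_p(D)/e$. So $p$ contributes at least $(kv_p(D)-e^2)\log p$.

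The part of $D$ supported on the primes $p\le\nu$ is $O_\nu(1)$. Hence the primes dividing $D$ contribute at least $(k-e^2)\log D-O(1)$ in total. Lemma \ref{lem_Vojta} and \eqref{eq_height} now give
\[ (k-e)\log Q+(k-e^2)\log D\le\Big(1+\frac1k\Big)(2\nu+1)\big(k\log D+\log Q\big)+O(1). \]
Substitute $\log Q=\log M+2\nu\log D+O(1)$. The terms $k(2\nu+1)\log D$ on the two sides cancel. Since $M\le D$, every remaining term other than $k\log M$ is $O_\nu(\log D)+O_{\nu,k}(1)$. This is \eqref{eq_goal}.\qed

\section{Known results toward Conjecture \ref{conj_Serre}}\label{sec_known}

\subsection{Equidistribution of Hecke eigenvalues}
Serre's argument combines two facts: a bounded degree leaves only finitely many values for $a_p(f)$, and the $p$-adic Plancherel measure has no atoms. Quantitative versions by Royer \cite{Roy00} and by Murty and Sinha \cite{MS09} save a power of $\log N$. Binder \cite{Bin17} removed the auxiliary prime from Serre's theorem. Sarnak and Zubrilina \cite{SZ} obtained their larger saving by using a growing set of primes. Shin and Templier \cite{ST14} proved logarithmic savings for classical groups, and asked whether a power can be saved for general reductive groups.

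\subsection{Elliptic curves}
When $k=2$ and $d=1$, Brumer and Silverman \cite{BS96} proved the bound $N^{1/2+\ep}$ and conjectured $N^\ep$. Work of Helfgott and Venkatesh \cite{HV06}, combined with bounds for $3$-torsion in class groups, lowers the exponent below $0.17$; see \cite[\S6]{PTW21}.

\subsection{Averages over the level}
Cowan and Martin \cite{CM23} conjecture that there are $O(X^{1-d/6+\ep})$ weight two newforms of degree $d$ and squarefree level at most $X$. Theorem \ref{thm_main} gives $O(X^{1+\ep})$ for every $d$ and every weight. Our method bounds the number of forms at each level, but it does not show that most levels have none.

\section{Appendices}\label{sec_app}

\subsection{Conductors}
The following is the argument of \cite[\S3]{ST14}, with attention to uniformity in the place.

\begin{lemma}\label{lem_cond}
The conductor of any $\pi\in\Fcal(N)$ has norm $\ll_{F,n,d}N^{n[F:\Q]}$.
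\end{lemma}

\begin{proof}
Suitably normalized, the local Langlands correspondence commutes with $\Aut(\C)$ (see \cite[\S3]{ST14}). So in the Weil--Deligne representation of $\pi_v$, inertia acts through a finite group whose character has values in $\Q(\pi)$. The sum of the Galois conjugates of this representation is faithful, has rational character, and has dimension at most $nd$. By Schur's bound, the order of the group is bounded in terms of $n$ and $d$.

Thus the Swan conductor vanishes for all $v$ outside a finite set depending only on $F,n,d$. At each place in this set it is bounded, because local extensions of bounded degree have bounded different. The conductor exponent is at most $n$ plus the Swan conductor, and the lemma follows.
\end{proof}

\subsection{Fields of coefficients}

\begin{lemma}\label{lem_coeff}
There is a finite extension $E/\Q_\ell$, depending only on $n,d,\ell$, such that every $\rho_\pi$ with $\pi\in\Fcal(N)$ is conjugate to a representation with values in $\GL_n(\Ocal_E)$.
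\end{lemma}

\begin{proof}
By the Chebotarev density theorem, the traces of $\rho_\pi$ lie in an extension $E_0/\Q_\ell$ of degree at most $d$. The $\overline\Q_\ell$-span of the image is a semisimple algebra, on which the trace form is nondegenerate. Choose a basis for it from the image. The coordinates of any other element of the image solve a nonsingular linear system over $E_0$, and so lie in $E_0$.

Hence the $E_0$-span of the image is an $E_0$-form of this algebra. It is semisimple of dimension at most $n^2$, so it splits over an extension of degree bounded in terms of $n$. The representation $\rho_\pi$ is defined over that extension. As $\Q_\ell$ has only finitely many extensions of bounded degree, one field $E$ serves for all $\pi$. Finally, a compact group preserves a lattice.
\end{proof}

\begin{thebibliography}{HLTT16}

\bibitem[Bar26]{Bar26} A. Barquero-Sanchez, \emph{Counting elliptic curves over $\Q$ with prescribed torsion by discriminant and conductor}, arXiv:2612.47143.

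\bibitem[Bin17]{Bin17} J. Binder, \emph{Fields of rationality of cusp forms}, Israel J. Math. 222 (2017).

\bibitem[BG06]{BG06} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge Univ. Press, 2006.

\bibitem[BP89]{BP89} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem[BS96]{BS96} A. Brumer and J. H. Silverman, \emph{The number of elliptic curves over $\Q$ with conductor $N$}, Manuscripta Math. 91 (1996).

\bibitem[BH97]{BH97} C. J. Bushnell and G. Henniart, \emph{An upper bound on conductors for pairs}, J. Number Theory 65 (1997).

\bibitem[CW79]{CW79} J. L. Carter and M. N. Wegman, \emph{Universal classes of hash functions}, J. Comput. System Sci. 18 (1979).

\bibitem[Clo90]{Clo90} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic Forms, Shimura Varieties, and $L$-functions I, Academic Press, 1990.

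\bibitem[CM23]{CM23} A. Cowan and K. Martin, \emph{Counting modular forms by rationality field}, arXiv:2301.10357.

\bibitem[Duk98]{Duk98} W. Duke, \emph{Bounds for arithmetic multiplicities}, Proc. ICM Berlin, Vol. II, 1998.

\bibitem[DK00]{DK00} W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).

\bibitem[EV05]{EV05} J. S. Ellenberg and A. Venkatesh, \emph{Counting extensions of function fields with bounded discriminant and specified Galois group}, Progr. Math. 235, Birkh\"auser, 2005.

\bibitem[GS01]{GS01} S. Gelbart and F. Shahidi, \emph{Boundedness of automorphic $L$-functions in vertical strips}, J. Amer. Math. Soc. 14 (2001).

\bibitem[HLTT16]{HLTT16} M. Harris, K.-W. Lan, R. Taylor and J. Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).

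\bibitem[HB02]{HB02} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).

\bibitem[HV06]{HV06} H. A. Helfgott and A. Venkatesh, \emph{Integral points on elliptic curves and $3$-torsion in class groups}, J. Amer. Math. Soc. 19 (2006).

\bibitem[JPSS83]{JPSS83} H. Jacquet, I. I. Piatetski-Shapiro and J. A. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

\bibitem[JS81]{JS81} H. Jacquet and J. A. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).

\bibitem[Kol07]{Kol07} J. Koll\'ar, \emph{Lectures on Resolution of Singularities}, Princeton Univ. Press, 2007.

\bibitem[MW89]{MW89} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem[MS09]{MS09} M. R. Murty and K. Sinha, \emph{Effective equidistribution of eigenvalues of Hecke operators}, J. Number Theory 129 (2009).

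\bibitem[OAI26]{OAI26} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, 11 December 2026.

\bibitem[PTW21]{PTW21} L. B. Pierce, C. L. Turnage-Butterbaugh and M. M. Wood, \emph{On a conjecture for $\ell$-torsion in class groups of number fields: from the perspective of moments}, Math. Res. Lett. 28 (2021).

\bibitem[Roy00]{Roy00} E. Royer, \emph{Facteurs $\Q$-simples de $J_0(N)$ de grande dimension et de grand rang}, Bull. Soc. Math. France 128 (2000).

\bibitem[SZ22]{SZ} P. Sarnak and N. Zubrilina, \emph{Convergence to the Plancherel measure of Hecke eigenvalues}, arXiv:2201.03523.

\bibitem[Sch15]{Sch15} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[Ser97]{Ser97} J.-P. Serre, \emph{R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$}, J. Amer. Math. Soc. 10 (1997).

\bibitem[ST14]{ST14} S. W. Shin and N. Templier, \emph{On fields of rationality for automorphic representations}, Compos. Math. 150 (2014).

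\bibitem[Sil05]{Sil05} J. H. Silverman, \emph{Generalized greatest common divisors, divisibility sequences, and Vojta's conjecture for blowups}, Monatsh. Math. 145 (2005).

\bibitem[Voj87]{Voj87} P. Vojta, \emph{Diophantine Approximations and Value Distribution Theory}, Lecture Notes in Math. 1239, Springer, 1987.

\bibitem[Voj98]{Voj98} P. Vojta, \emph{A more general abc conjecture}, Int. Math. Res. Not. 1998, no. 21.

\bibitem[Yas18]{Yas18} T. Yasuda, \emph{Vojta's conjecture for singular varieties}, preprint.

\end{thebibliography}

\end{document}
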